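# The exact double exponential stability time of generic invariant tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bounemoura, Fayad and Niederman proved that a generic Diophantine invariant torus of an analytic or Gevrey Hamiltonian is stable for at least a doubly exponential time. We sharpen their lower bound and prove that, in three or more degrees of freedom, a generic Hamiltonian attains the sharpened bound along a sequence of radii. This determines the generic stability exponent for every Diophantine frequency and every Gevrey class, including the analytic class.

## 1. Introduction

Let $n\ge3$, $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$, and let $B\subset\mathbb R^n$ be an open ball centred at $0$. We consider Hamiltonians
$$H(\theta,I)=\omega\cdot I+O(|I|^2)\quad\text{on }\mathbb T^n\times B$$
in the Gevrey space $G^\alpha_L$, $\alpha\ge1$, with norm $\sup_j L^{-|j|}j!^{-\alpha}\sup|\partial^jH|$. The case $\alpha=1$ is the analytic one. The vector $\omega$ is *$\tau$-Diophantine* if $\inf_{l\in\mathbb Z^n\setminus0}|l|^\tau|l\cdot\omega|>0$, and $\tau(\omega)\ge n-1$ is the infimum of such $\tau$.

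Let $T_H(\rho,\rho')\in(0,\infty]$ be the infimum of the times in which an orbit goes from $|I|<\rho$ to $|I|>\rho'$. Put $T_H(\rho)=T_H(\rho,2\rho)$.

### Known results

Morbidelli and Giorgilli [MG] discovered double exponential stability in the analytic quasi-convex case. Bounemoura, Fayad and Niederman [BFN, Theorem A] proved that
$$T_H(\rho)\ge\exp\exp\big(c\rho^{-1/(\alpha(1+\tau))}\big)\tag{1}$$
if $\omega$ is $\tau$-Diophantine and

**(G)** the Birkhoff polynomial of $H$ of degree $[n^2/2+2]$ is stably steep, in the sense of [BFN, Definition 2].

They showed that (G) is open, and that it can be achieved by adding an arbitrarily small polynomial in $I$ without constant or linear terms.

In the other direction, Fayad and Sauzin [FS] constructed quasi-convex examples for $\alpha>1$ with escape time at most $\exp\exp(C\rho^{-1/(\alpha-1)})$ along a sequence of radii. They left open three questions: whether the exponent in (1) can be attained, whether analytic examples exist, and whether such upper bounds are generic.

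The analytic unstable tori of Farré and Fayad [FF] have degenerate normal forms. For $n\ge5$, Fayad, Paradela, Saprykina and Seara [FPSS, Theorem C] recently approximated generic integrable analytic Hamiltonians by ones with a Lyapunov unstable torus. That theorem gives no time estimate.

### New results

Let
$$K_\omega(\rho)=\min\{|l|:\ l\in\mathbb Z^n\setminus0,\ |l\cdot\omega|\le\rho|l|\}$$
be the lowest order of a resonance within distance $\rho$ of $\omega$. Norms of vectors are Euclidean.

**Theorem 1.** *If $\omega$ is Diophantine and $H\in G^\alpha_L$ satisfies (G), there are $c,C>0$ such that, for all small $\rho$,*
$$T_H(\rho)\ge\exp\exp\big(cK_\omega(C\rho)^{1/\alpha}\big).$$

This contains (1), since $K_\omega(\rho)\ge c\rho^{-1/(1+\tau)}$. It is stronger at the scales where the Diophantine inequality is far from equality. For single exponential stability, bounds in terms of an arithmetic function of $\omega$ appear in [B].

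By a *polynomial* we mean a finite sum $P=\sum P_{l,j}e^{il\cdot\theta}I^j$. Fix a Banach space $\mathcal E$ of real functions that are $O(|I|^2)$, continuously embedded in some $G^\alpha_L$. Assume that the real polynomials that are $O(|I|^2)$ form a dense subspace and that, for some $C_0\ge1$,
$$\|P\|_{\mathcal E}\le\langle P\rangle:=\sum|P_{l,j}|\exp\big(C_0(1+|j|+|l|^{1/\alpha})\big).$$
The weight $\langle\cdot\rangle$ is submultiplicative. Two examples of such spaces are:

* the closure of these polynomials in $G^\alpha_L$;
* for $\alpha=1$, the real functions $O(|I|^2)$ that are holomorphic on $\{|\operatorname{Im}\theta|<s,\ |I|<s\}$ and continuous on its closure, with the sup norm (here $\bar B\subset\{|I|<s\}$).

*Generic* means: in a dense $G_\delta$ subset of $\mathcal H=\omega\cdot I+\mathcal E$.

**Theorem 2 (main theorem).** *Let $n\ge3$, $\alpha\ge1$, and let $\omega$ be Diophantine. For generic $H\in\mathcal H$ and every sufficiently large $C$,*
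$$0<\liminf_{\rho\to0}\frac{\log\log T_H(\rho)}{K_\omega(C\rho)^{1/\alpha}}<\infty,
\qquad
\liminf_{\rho\to0}\frac{\log\log\log T_H(\rho)}{\log(1/\rho)}=\frac1{\alpha(1+\tau(\omega))}.$$
*If $0<\liminf_{|l|\to\infty}|l|^\tau|l\cdot\omega|<\infty$, then generically (1) is optimal up to the value of $c$.*

This answers the three questions of [FS]. The upper bounds come from a result that needs no Diophantine condition. Call $k\in\mathbb Z^n\setminus0$ a *record* if it minimizes $|l|^{3/2}|l\cdot\omega|$ over $0<|l|\le|k|$, and put $r_k=|k\cdot\omega|/|k|$. By Dirichlet's theorem, a non-resonant $\omega$ has infinitely many records, and they satisfy $r_k\le C|k|^{-n}\le C|k|^{-3}$.

**Theorem 3.** *There is $m=m(n)$ with the following property. Let $\omega$ be non-resonant and let $\mathcal S$ be an infinite set of records. For generic $H\in\mathcal H$ there are $C_H>0$ and $k_j\in\mathcal S$ with $|k_j|\to\infty$ such that, for $\rho_j=C_Hr_{k_j}$,*
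$$T_H(\rho_j,j\rho_j)\le\exp\big(r_{k_j}^{-6m}\exp(6C_0|k_j|^{1/\alpha})\big).$$

The upper bounds hold along a sequence of radii and on a residual set. We do not claim prevalence or Lyapunov instability.

### Method

We follow Arnold's mechanism [A] along the resonance $k$. The splitting of separatrices that we create is doubly exponentially small. The uncontrolled remainder of the normal form may be far larger, and may open gaps in the transition chain. The main step (Lemmas 8 and 9) closes these gaps, to a precision beyond the splitting, by a perturbation that is small in $\mathcal E$.

Counterterms go back to Moser [M2]. Our use of them is in the spirit of Krikorian's announced density of locally integrable systems (see [FPSS]), which we do not use. Parametric transversality and shadowing by means of the twist are classical ideas. We prove the quantitative versions that we need.

## 2. An averaging lemma

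Let $\mathcal K\subset\mathbb R^n$ be bounded, open, convex and symmetric. Consider the complex domain $\mathcal D=\{\operatorname{Im}\theta\in\mathcal K,\ |I|<\rho\}$, and define $t\mathcal D$ by scaling $\mathcal K$ and $\rho$. A holomorphic function bounded by $1$ on $\mathcal D$ has Fourier coefficients at most $e^{-\|l\|}$, where $\|l\|=\sup_{v\in\mathcal K}l\cdot v$. Hamiltonians and coordinate changes below are real for real arguments.

**Lemma 4.** *There is an integer $m_0=m_0(n)\ge2$ such that the following holds for small $r$. Suppose that $\rho\ge r$ and that $\mathcal K$ contains the ball of radius $r$. Let $\Pi$ be the projection on a symmetric set $\mathcal L$ of at most $r^{-n-1}$ Fourier modes. Let $h(I)$ and $f$ be holomorphic on $\mathcal D$, with $|l\cdot\nabla h|\ge r$ for $l\in\mathcal L$ and $|f|\le\mu\le r^{3m_0}$. Then there is an exact symplectic map $\Phi:\frac12\mathcal D\to\mathcal D$ with $(h+f)\circ\Phi=h+f_*$ and*
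$$|\Phi-\mathrm{id}|,\ |f_*|\le r^{-m_0}\mu,\qquad|f_*-f+\Pi f|\le r^{-m_0}\mu^2,\qquad|\Pi f_*|\le\mu^{1/(2r)}.$$

*Proof.* Start from $f_0=f$. Solve $\{h,\chi\}=-\Pi f_i$ mode by mode, so that $|\chi|\le r^{-n-2}|\Pi f_i|$. The time-one map of $\chi$ turns $h+f_i$ into $h+f_{i+1}$, where
$$f_{i+1}=f_i-\Pi f_i+\int_0^1\{f_i-(1-t)\Pi f_i,\chi\}\circ\phi_\chi^t\,dt.$$
Make $\lceil1/r\rceil$ steps, each losing a width of order $r^2$. While $|f_i|\le3r^{-n-1}\mu$, Cauchy estimates bound the integral and its image under $\Pi$ by $r^{-C(n)}\mu|\Pi f_i|$. For large $m_0$ this is at most $\mu^{1/2}|\Pi f_i|$. Summing the geometric series closes the induction and gives the estimates. ∎

We set $m=5m_0$.

## 3. Proof of Theorem 1

Let $\omega$ be $\tau$-Diophantine, $a=1/(\alpha(1+\tau))$ and $\beta=1+1/a$. We use two known results.

**(F1)** ([MP]; [BFN, Theorem 2.1].) Near $I=0$ there are a smooth symplectic map $\Phi_*$ with action component $I+O(|I|^2)$, and a $\beta$-Gevrey function $h_*$ whose Taylor series is the Birkhoff series, such that $H\circ\Phi_*=h_*(I)+O(\exp(-c|I|^{-a}))$.

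**(F2)** ([BFN, Proposition 3.2 and Theorem A.1].) Assume (G), and fix a Gevrey space containing $h_*$. There are $b,c>0$ with the following property. Let $\rho$ be small, let $h(I)$ be sufficiently close to $h_*$ in this space, and let $\|f\|\le\mu\le\rho^{1/b}$. Then orbits of $h+f$ starting in $|I|<5\rho/4$ stay in $|I|<3\rho/2$ for $|t|\le\exp(c\mu^{-b})$.

Finitely many Birkhoff steps transform $H$ into $h_0(I)+f$, where $h_0$ is a polynomial and $f=O(|I|^{m+1})$ is $\alpha$-Gevrey. Choose $C_1$ so that $|\nabla h_0-\omega|\le(C_1-1)\rho$ on the complex ball $|I|<40\rho$. Put $K=K_\omega(C_1\rho)$. Then $|l\cdot\nabla h_0|\ge\rho$ on this ball for $0<|l|<K$. Moreover
$$c\rho^{-1/(1+\tau)}\le K\le C/\rho,$$
the second inequality because every point of $\omega^\perp$ is within bounded distance of $\mathbb Z^n$.

The Fourier–Taylor coefficients of $f$ are at most $C^{1+|j|}j!^{\alpha-1}e^{-2c_1|l|^{1/\alpha}}$. Truncate $f$ at $|l|\le K$, $|j|\le K^{1/\alpha}$. Since $K^{1-1/\alpha}\rho\to0$, the error on the real domain $|I|<40\rho$ is at most $e^{-cK^{1/\alpha}}$. The truncation is $O(\rho^{m+1})$ for $|\operatorname{Im}\theta|<c_1K^{1/\alpha-1}$, $|I|<40\rho$.

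Apply Lemma 4 to the truncation, with $r=\rho$ and $\mathcal L=\{0<|l|<K\}$, and bound the modes $|l|\ge K$ by their exponential decay. We obtain an exact symplectic map $\Phi_\rho$, moving actions by $O(\rho^2)$, such that
$$H\circ\Phi_\rho=h_\rho(I)+f_\rho,\qquad|f_\rho|\le e^{-cK^{1/\alpha}}\qquad(|I|<10\rho).$$
By Cauchy estimates and composition, the derivatives of order $j$ of $h_\rho$ and $f_\rho$ are at most $(C/\rho)^{j+1}j!^\alpha$.

The images of $\mathbb T^n\times\{I\}$ under $\Phi_\rho$ and $\Phi_*$ are graphs of closed one-forms of the same cohomology class $I$. They therefore intersect. Evaluating $H$ at an intersection point gives $|h_\rho-h_*|\le\exp(-c\rho^{-a})$.

Let $g$ be either $f_\rho$ or $h_\rho-h_*$, multiplied by a $\beta$-Gevrey cutoff in $I/\rho$ that equals $1$ for $|I|\le4\rho$ and $0$ for $|I|\ge5\rho$. Let $\mu\le\exp(-c\rho^{-a})$ be the corresponding bound on $|g|$. The Landau–Kolmogorov inequality between the orders $0$ and $2j$ gives
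$$|D^jg|\le\mu^{1/2}(C/\rho)^{j+1}j!^\beta.$$
Fix $\beta'>\beta+1/a$. The $G^{\beta'}_1$ norm of $g$ is then at most $\mu^{1/2}\exp(C\rho^{-1/(\beta'-\beta)})\le\mu^{1/4}$. So (F2) applies in a fixed Gevrey space, with a perturbation of size $e^{-cK^{1/\alpha}/4}$. This proves Theorem 1. ∎

## 4. Reduction to a perturbation statement

Let $k$ run through a sequence of records with $k\cdot\omega>0$, $|k|\to\infty$ and $k/|k|\to\xi\in\omega^\perp$. Write
$$K=|k|,\qquad r=r_k,\qquad\varepsilon=r^m\exp(-C_0K^{1/\alpha}).$$
Let $Q$ be the mean of $\partial_I^2H(\theta,0)$. Call $H$ *non-degenerate* if the form $Q$ is non-degenerate on $\omega^\perp$ and $\kappa:=Q\xi\cdot\xi\ne0$. This is an open and dense condition.

**Proposition 5.** *Let $H\in\mathcal H$ be a non-degenerate polynomial and let $A>0$. There are $H_k\to H$ in $\mathcal H$ such that, for large $K$, some orbit of $H_k$ goes from $|I|<2r/|\kappa|$ to $|I|>Ar$ in time less than $\exp(\varepsilon^{-6})$.*

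*Proof of Theorem 3.* Up to signs, $\mathcal S$ contains a sequence as above. For $j\ge2$, let $\mathcal O_j$ be the set of non-degenerate $H$ such that $T_H(\rho,j\rho)<\exp(\varepsilon^{-6})$ for some $k$ in the sequence with $|k|\ge j$, where $\rho=2r_k/|\kappa(H)|$. This set is open by continuous dependence of orbits, and dense by Proposition 5. Baire's theorem concludes the proof. ∎

*Proof of Theorem 2.* Condition (G) is open and dense in $\mathcal H$, so Theorem 1 gives the lower bounds. For Diophantine $\omega$ we have $\log(1/r_k)=O(\log|k|)$. Theorem 3 therefore gives, for large $j$,
$$\log\log T_H(\rho_j)\le7C_0|k_j|^{1/\alpha}.\tag{2}$$
A record satisfies $|l\cdot\omega|\ge r_k|k|$ for $0<|l|\le|k|$. Hence $K_\omega(Cr_k)\ge|k|/C$ for $C\ge1$, and the first assertion follows.

Suppose that $|l\cdot\omega|\le C|l|^{-\tau'}$ with $\tau'>3/2$. A minimizer $k$ of $|k|^{3/2}|k\cdot\omega|$ over $0<|k|\le|l|$ is a record, and
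$$|k|^{3/2}|k\cdot\omega|\le C|l|^{3/2-\tau'}\le C|k|^{3/2-\tau'}.$$
Thus $|k|\le(C/r_k)^{1/(1+\tau')}$. Form $\mathcal S$ from such records, with $|l|\to\infty$ and $\tau'\to\tau(\omega)$, or with $\tau'=\tau$ for the last assertion. The displayed inequality and non-resonance show that $\mathcal S$ is infinite. Now (2) gives the remaining upper bounds. ∎

## 5. Proof of Proposition 5

Asymptotic statements refer to $K\to\infty$ and are uniform in the other variables. Constants may depend on $H$ and $A$. Recall that $K\le Cr^{-1/3}$.

A quantity is *moderate* if it is $O(\varepsilon^{-C})$ for some $C$, and *negligible* if it is $O(\varepsilon^C)$ for every $C$. The letter $\mathsf M$ denotes moderate quantities, such as $K$ or $1/r$, and may change from line to line. For holomorphic functions, both properties pass to derivatives of any fixed order after shrinking the domain by $1/\mathsf M$. We use the scales
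$$N=\lceil\varepsilon^{-6}\rceil,\qquad\delta=\exp(-\varepsilon^{-5}),\qquad\eta=\delta^{4n},\qquad T_0=\eta^{-4}.$$
Thus $N$ is moderate, while $\delta$ and $T_0^2e^{-N}$ are negligible.

### Step 1. Creating a pendulum

Put
$$u(I)=\Big(\frac{k\cdot QI}{k\cdot\omega}\Big)^2,\qquad H_1=H+\varepsilon\kappa\,u(I)\cos(k\cdot\theta).$$
Then $\langle H_1-H\rangle=O(r^{m-2})$. Define
$$\mathcal D_R=\{|\operatorname{Im}\theta|<R,\ |k\cdot\operatorname{Im}\theta|<R,\ |I|<Rr\}.$$
We write $l^\perp$ for the orthogonal projection of a vector $l$ on the hyperplane $k^\perp$.

**Lemma 6.** *For any fixed $R\ge1$ there is an exact symplectic map $\Phi$ on $\mathcal D_{4R}$, moving $\theta$ by at most $r^{0.9}$ and $I$ by at most $r^{1.9}$, such that $H_1\circ\Phi-H^0$ is negligible, where*
$$H^0=h(I)+\varepsilon\kappa V(k\cdot\theta,I),$$
$$h=\omega\cdot I+\tfrac12QI\cdot I+O(r^3),\qquad V(q,I)=u(I)\cos q+o(1),$$
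*and $V$ is $2\pi$-periodic in $q$.*

*Proof.* Let $S=\log(1/r)/\sqrt{\log K}$. Then $S\to\infty$, $e^S=r^{-o(1)}$ and $SK/\log(1/\varepsilon)\to\infty$. Choose $\gamma\to0$ so slowly that $\gamma\ge1/K$ and $\gamma SK/\log(1/\varepsilon)\to\infty$. Set
$$\mathcal L=\{l\in\mathbb Z^n\setminus\mathbb Zk:\ |l^\perp|\le\gamma K,\ |l|\le\gamma^{-1/5}K\}.$$

Let $l\in\mathcal L$. By Dirichlet's theorem there are integers $1\le t\le\gamma^{-1/2}$ and $j$ with $|t\,l\cdot k/K^2-j|\le\gamma^{1/2}$. Records are primitive, so $l'=tl-jk\neq0$. Also $|l'|\le2\gamma^{1/2}K$ and $|j|\le2t\gamma^{-1/5}$. The record property gives $|l'\cdot\omega|\ge(2\gamma^{1/2})^{-3/2}rK$. Hence, whenever $\Omega=\omega+O(r)$,
$$|l\cdot\Omega|\ge rK\big(2^{-3/2}\gamma^{-1/4}-C\gamma^{-1/5}\big)\ge r.\tag{3}$$

Finitely many Birkhoff steps, generated by fixed polynomials, transform $H$ into $h_0(I)+O(r^{m+1-o(1)})$ on $\{|\operatorname{Im}\theta|<4S,\ |I|<100Rr\}$. They move $\theta$ by at most $r^{1-o(1)}$ and $I$ by at most $r^{2-o(1)}$. By (3), Lemma 4 applies to the modes $0<|l|\le\gamma K$. On a quarter of the domain, the higher modes sum to $O(e^{-\gamma SK/2})$. There $H$ becomes $h(I)$ plus a negligible term.

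Now add $H_1-H$, written in the new coordinates. It is $O(\varepsilon^{3/4})$ for
$$\operatorname{Im}\theta\in\mathcal K=\{|v|<S,\ |k\cdot v|<\tfrac14\log(1/\varepsilon)\}.$$
Apply Lemma 4 with this $\mathcal K$ and the set $\mathcal L$. The modes in $\mathcal L$ become negligible. The modes in $\mathbb Zk$ give $\varepsilon\kappa V$, of the stated form because $r^{-m_0}\varepsilon^{3/2}=o(\varepsilon)$ and $Kr^{0.9}\to0$. For all other modes,
$$\|l\|\ge\max\big(S|l^\perp|,\ |l|\log(1/\varepsilon)/(4K)\big),$$
so $\|l\|/\log(1/\varepsilon)\to\infty$ uniformly. Since $\sum_le^{-\|l\|/8}\le CK^n$, these modes have a negligible sum on a quarter of the domain, which contains $\mathcal D_{4R}$. ∎

**Lemma 7.** *Let $g$ be holomorphic on $\mathcal D_{3R}$ with $|g|\le M$, and let $D\ge r^{-0.1}$. There is a polynomial $g^D$, real if $g$ is real, such that*
$$|g^D\circ\Phi-g|\le Me^{-D/5}\ \text{ on }\mathcal D_R,\qquad\langle g^D\rangle\le M\exp(CDr^{-1/3}).$$

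*Proof.* Since $Kr^{0.9}\to0$, the function $g\circ\Phi^{-1}$ is defined on $\mathcal D_{2R}$, and $\Phi(\mathcal D_R)\subset\mathcal D_{3R/2}$. On $\mathcal D_{3R/2}$, its part of mode $l$ and degree $j$ in $I$ is at most $Me^{-|l|/(2K)}(3/4)^j$. Truncate at $|l|\le KD$, $j\le D$. The error is at most $CMK^ne^{-D/4}$. Cauchy estimates give $\langle g^D\rangle\le M\exp(CD(K+\log(1/r)))$. ∎

### Step 2. The cylinder and the path

We fix a large constant $R'$, and then $R$ large in terms of $R'$ and $C_0$. Write
$$\theta=\psi+qk/K^2,\qquad I=J+pk,$$
with $J\in k^\perp$ and $\psi\in\mathbb T_k=k^\perp/\Lambda$, where $\Lambda=2\pi(\mathbb Z^n\cap k^\perp)$. These are coordinates on a covering, and $I\cdot d\theta=J\cdot d\psi+p\,dq$. The torus $\mathbb T_k$ has dimension $d=n-1$ and moderate diameter. Its Fourier modes form the lattice $\Lambda^*=\{l^\perp:l\in\mathbb Z^n\}$. Nonzero modes have length at least $1/K$, and at most $CK(1+t)^d$ modes have length at most $t$.

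For complex $|J|<R'r$, the equation $k\cdot\nabla h=0$ has a solution $p_*(J)$, because $\kappa\ne0$. At this point $u=1+O(r)$. With $p=p_*(J)+\sqrt\varepsilon\,\hat p/K$ and $\hat p$ bounded,
$$H^0=h(J+p_*k)+\varepsilon\kappa\big(\tfrac12\hat p^2+\cos q+o(1)\big).\tag{4}$$
So, for each real $J$, there is a saddle at $(q,\hat p)=o(1)$, joined by a separatrix to its translate by $2\pi$.

We use Moser's normal form ([M1]; see [CG] for parameters). A holomorphic function close to $\frac12\hat p^2+\cos q$ becomes a function of the product of the coordinates in an area-preserving chart centred at its saddle. The chart has uniform size and bounds, and depends holomorphically on parameters.

Undoing the scaling gives area-preserving charts $(x,y)\mapsto(q,p)$ for $|x|,|y|\le\varepsilon$, on which $q=o(1)$. Write $p\,dq-y\,dx=dF+\phi(J,x,y)\cdot dJ$ and put $\psi=\varphi+\phi$. This defines an exact symplectic chart $\Xi(\varphi,J,x,y)$, with moderate bounds, in which
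$$H^0\circ\Xi=\mathcal Z:=Z^0(J)+xy\,g^0(J,xy),$$
$$Z^0=h(J+p_*k)+O(\varepsilon),\qquad g^0=(1+o(1))\lambda,\qquad\lambda:=|\kappa|K\sqrt\varepsilon.$$

Let $Z(J)$ be negligibly close to $Z^0$. Define $(v,E)$ by
$$\nabla Z(J)=\mathfrak a\,(\omega+rv),\qquad v\cdot\omega=0,\qquad Z(J)=rE,$$
where $\mathfrak a=1+o(1)$ is a scalar. Then $v$ lies in the affine space $\mathcal A=\{v\cdot\omega=0,\ k\cdot v=-K\}$, of dimension $n-2\ge1$. Let $Y=(J+p_*k)/r$, and let $\mathrm{pr}$ be the orthogonal projection on $\omega^\perp$. We have
$$(v,E)=(\mathrm{pr}\,QY,\ \omega\cdot Y)+o(1).$$
By non-degeneracy, this linear map of $Y\in\mathbb R^n$ is invertible. Hence $J/r\mapsto(v,E)$ is $o(1)$-close to an affine isomorphism onto $\mathcal A\times\mathbb R$, bounded together with its inverse. It is therefore a holomorphic coordinate system, covering any prescribed bounded set if $R'$ is large.

Choose $v_0\in\mathcal A$ with $v_0=-\mathrm{pr}\,Q\xi/\kappa+o(1)$, and choose $v_1\perp\omega,k$ of large fixed length. Write $(v,E)=(v_0+sv_1,0)+w$ with $w\perp(v_1,0)$. Denote the corresponding action by $J_Z(s,w)$, and put $c_Z(s)=J_Z(s,0)$. Our path is $c_Z([0,1])$. We choose $|v_1|$, and then $R'$, so that the path lies in $|J|<R'r/4$ and
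$$|Y|=1/|\kappa|+o(1)\ \text{ at }s=0,\qquad|Y|>2A\ \text{ at }s=1.\tag{5}$$

For $l\in\Lambda^*$ with $0<|l|\le N$, put $d_l(s)=l\cdot(\omega+rv_0+rsv_1)$. Let $s_l\in\mathbb R\cup\{\infty\}$ be its zero. The affine function $v\mapsto l\cdot(\omega+rv)$ reaches modulus at least $cr^2/K$ on the ball of radius $r$ about $v_0$ in $\mathcal A$. There are moderately many $l$. By a measure estimate we can therefore move $v_0$ within this ball so that $|d_l(0)|\ge1/\mathsf M$ for all of them. It follows that
$$|d_l(s)|\ge\min(1,|s-s_l|)/\mathsf M\qquad(s\in\mathbb C,\ |s|\le2).\tag{6}$$

Put $\sigma=C_0+1$. For $1\le t\le3$, let $\mathcal U_t$ be the complex domain
$$|\operatorname{Im}\varphi|<\sigma+t,\quad|x|,|y|<t\varrho,\quad J=J_{Z^0}(s,w),\quad\operatorname{dist}(s,[0,1])<t\varrho,\quad|w|<t\varrho.$$
Here $\varrho$ is a fixed power of $\varepsilon$, so small that on $\mathcal U_3$
$$N|\operatorname{Im}\phi|\le1,\qquad N|\operatorname{Im}\nabla Z^0|=o(\lambda).\tag{7}$$

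### Step 3. Global counterterms

**Lemma 8.** *Let $t\in[1,3]$, and let $\mathcal R$ be a symmetric set of modes $l\in\Lambda^*$ with $0<|l|\le N$. For each $l\in\mathcal R$, prescribe a point $J_l=J_{-l}$ in the action domain of $\mathcal U_3$, and a 1-jet at $J_l$ of size at most $e^{-(\sigma+t)|l|}$. There is a polynomial $P=O(|I|^2)$ such that:*

* *for $l\in\mathcal R$, the $l$-th Fourier coefficient of $P\circ\Phi\circ\Xi(\varphi,J,0,0)$ has the prescribed jet at $J_l$;*
* *$\langle P\rangle$ and $\sup_{\mathcal U_t}|P\circ\Phi\circ\Xi|$ are moderate.*

*The polynomial is linear in the jets and holomorphic in the points. It is real if the points are real and opposite modes have conjugate jets.*

It is essential that no width is lost in $\varphi$.

*Proof.* Lift each $l$ to $\tilde l=l+\beta_lk\in\mathbb Z^n$, with $|\beta_l|\le1/2$ and $\beta_{-l}=-\beta_l$. We first construct polynomials $P_l$, with $P_{-l}=\overline{P_l}$, such that
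$$P_l\circ\Phi=e^{i\tilde l\cdot\theta}(1+O(r^{0.4}))\ \text{ on }\mathcal D_R,\qquad\langle P_l\rangle\le\mathsf Me^{\sigma|l|}.\tag{8}$$
Note that $\langle e^{i\tilde l\cdot\theta}\rangle\le C\varepsilon^{-1}e^{C_0|l|}$. If $|\tilde l|\le r^{-1/2}$, take $P_l=e^{i\tilde l\cdot\theta}$. Otherwise write $e^{i\tilde l\cdot\theta}\circ\Phi=e^{i\tilde l\cdot\theta}/g$, where $|g|^{\pm1}\le\exp(|\tilde l|r^{0.9})$. Take $P_l=e^{i\tilde l\cdot\theta}g^D$ with $D=|\tilde l|r^{0.4}$. In this case $|\tilde l|\le2|l|$ and $Dr^{-1/3}=o(|l|)$, so Lemma 7 gives (8).

On the cylinder $x=y=0$, the Fourier coefficients in $\varphi$ and in $\psi$ differ by the factor $e^{il\cdot\phi(J,0,0)}$. By (7), this changes the sizes of the jets by a moderate factor. We may therefore work with $\psi$, on the large domain $|\operatorname{Im}\psi|<\sigma+4$, $|J|<R'r$.

We look for
$$P=u(I)\sum_{l\in\mathcal R}a_l(I^\perp)P_l,$$
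with affine functions $a_l$. Let $|a_l|$ be the supremum of $a_l$ on $|J|<R'r$. On the cylinder, $q=q_*(J)=o(1)$, and the $l$-th summand composed with $\Phi$ equals
$$e^{il\cdot\psi}\big(e^{i\beta_lq_*(J)}a_l(J)+O(r^{0.4}|a_l|)\big).$$
In the norm $\sum_{l'}e^{(\sigma+t)|l'|}\sup_J|f_{l'}(J)|$, its distance from $a_l(J)e^{il\cdot\psi}$ is at most
$$\Big(o(1)+Cr^{0.4}\sum_{l'\in\Lambda^*}e^{-|l'|}\Big)|a_l|e^{(\sigma+t)|l|}=o(1)\,|a_l|e^{(\sigma+t)|l|},$$
because $Kr^{0.4}\to0$.

Consider the linear map sending $(a_l)$ to the first-order Taylor polynomials, at the points $J_l$, of the Fourier coefficients indexed by $\mathcal R$. Since $|J_l|\le R'r/2$, Cauchy estimates show that this map is $\mathrm{Id}+o(1)$ in the norm $\sum|a_l|e^{(\sigma+t)|l|}$. Inverting it gives $\sum|a_l|e^{(\sigma+t)|l|}\le\mathsf M$. The bounds on $P$ now follow from (7) and (8). The last assertions follow from the uniqueness of $(a_l)$. ∎

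### Step 4. Closing the gaps

We first introduce the parameters that will split the separatrix. Let $(\zeta_i)$ be a basis of the real trigonometric polynomials of degree at most $3$ on $\mathbb T^n$. Put $\nu=\lceil\varepsilon^{-2}\rceil$, $D=\varepsilon^{-3}$, and
$$W_i^0=\sin^{2\nu}(k\cdot\theta/2)\,\zeta_i(\theta),\qquad W_i=u\cdot(W_i^0)^D,$$
where the superscript $D$ denotes the approximation of Lemma 7. Since $|W_i^0|\le e^{C\nu}$ on $\mathcal D_{3R}$, that lemma gives
$$\langle W_i\rangle\le\exp(\varepsilon^{-4}),\qquad W_i\circ\Phi=(u\circ\Phi)W_i^0+\text{negligible}\ \text{ on }\mathcal D_R.\tag{9}$$
In particular $W_i\circ\Phi\circ\Xi$ is negligible on $\mathcal U_3$, where $q=o(1)$.

**Lemma 9.** *For complex parameter vectors $|b|<1$ there are polynomials $P_b=O(|I|^2)$ and exact symplectic maps $\Psi_b:\mathcal U_2\to\mathcal U_3$, holomorphic in $b$ and real for real $b$, with the following properties. Put $H_b=H_1+b\cdot W+P_b$. Then*
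$$F:=H_b\circ\Phi\circ\Xi\circ\Psi_b=Z(J)+xy\,g(\varphi,J,x,y)+f(\varphi,J,x,y),$$
*and $\langle P_b\rangle$, $\Psi_b-\mathrm{id}$, $Z-Z^0$, $g-g^0$ and $f$ are negligible. Moreover,*
$$|f|+|\partial_Jf|\le\mathsf Me^{-N}\tag{10}$$
*when $J\in c_Z([0,1])$, $|\operatorname{Im}\varphi|<1$ and $|x|,|y|<\varrho$.*

*Proof.* For any function $F$, let $Z_F(J)$ be the mean of $F(\cdot,J,0,0)$, and put
$$\hat F=F|_{y=0}+F|_{x=0}-F|_{x=y=0}-Z_F.$$
Then $F-Z_F-\hat F$ is divisible by $xy$. Define $\Theta_ZF$ by keeping the modes $|l|\le N$ of $\hat F$ and taking the Taylor polynomial of degree one in $w$, in the coordinates $J=J_Z(s,w)$. The operator $\Theta_Z$ is linear, and $\Theta_Z\mathcal Z=0$ for every $Z$.

We describe one step of an iteration. It shrinks $\mathcal U_t$ a bounded number of times, each time decreasing $t$ by $N^{-2}$. All moderate constants are independent of the step.

Let $\Psi$ be the current transformation, $F$ the current Hamiltonian, and $Z=Z_F$. Assume that $|F-\mathcal Z|$ and $|\Psi-\mathrm{id}|$ are at most a negligible $\mu$. The domains defined by $J_Z$ and by $J_{Z^0}$ then differ negligibly. Put $\mathsf e=\sup|\Theta_ZF|\le\mathsf M\mu$.

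*(a) The counterterm.* Let $\mathcal R$ consist of the modes $0<|l|\le N$ for which $s_l$ lies in the current $s$-domain, slightly shrunk. This set does not depend on $b$. The $l$-th Fourier coefficient of $F|_{x=y=0}$ has a 1-jet at $c_Z(s_l)$ that is determined by $\Theta_ZF$. Its size is at most $\mathsf M\mathsf e\,e^{-(\sigma+t)|l|}$. Lemma 8 gives a polynomial $P$ that cancels all these jets. With $\tilde P=P\circ\Phi\circ\Xi$ and $X=\Theta_Z(F+\tilde P)$,
$$\langle P\rangle+|\tilde P|+|X|\le\mathsf M\mathsf e.$$

*(b) The homological equation.* We solve
$$\big(\nabla Z\cdot\partial_\varphi+g^0(J,0)(x\partial_x-y\partial_y)\big)\chi=X\pmod{w^2}.\tag{11}$$
For the terms $e^{il\cdot\varphi}x^j$ and $e^{il\cdot\varphi}y^j$ with $j\ge1$, the divisor is $il\cdot\nabla Z\pm jg^0$. By (7), its modulus is at least $\lambda/2$.

For $j=0$ we have $l\ne0$. The divisor is $i\mathfrak a\,(d_l(s)+d_l'\cdot w)$, with a constant vector $d'_l$ of moderate size. Write the corresponding coefficient of $X/(i\mathfrak a)$ as $X^0(s)+X^1(s)\cdot w+O(w^2)$, and set
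$$\chi_l=\frac{X^0}{d_l}+\Big(\frac{X^1}{d_l}-\frac{X^0d_l'}{d_l^2}\Big)\cdot w.$$
If $l\in\mathcal R$, then by (a) $X^0$ has a double zero at $s_l$ and $X^1$ vanishes there. So $\chi_l$ is holomorphic. We bound it by (6), using the maximum principle on a disc of radius comparable to $\varrho N^{-2}$ about $s_l$. If $l\notin\mathcal R$, then $|s-s_l|\ge\varrho N^{-2}$ on the next smaller domain, and (6) applies directly. Summing the terms gives $|\chi|\le\mathsf M\mathsf e$.

*(c) The new error.* Add $P$ to the Hamiltonian and replace $\Psi$ by $\Psi\circ\phi^1_\chi$. The new Hamiltonian in the chart is
$$F_+=(F+\tilde P\circ\Psi)\circ\phi_\chi^1=F+\tilde P+\{Z+xy\,g^0,\chi\}+O(\mathsf M\mu\mathsf e).$$
On $xy=0$ the bracket is minus the left side of (11). Hence $|\Theta_ZF_+|\le\mathsf M\mu\mathsf e$.

The new mean $Z_+$ differs from $Z$ by at most $\mathsf M\mathsf e$, and the same holds for the associated coordinates. Therefore
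$$|(\Theta_{Z_+}-\Theta_Z)F_+|=|(\Theta_{Z_+}-\Theta_Z)(F_+-\mathcal Z)|\le\mathsf M\mathsf e\mu.$$
So $\mathsf e_+\le\mathsf M\mu\mathsf e$, while $F$, $\Psi$ and the counterterm change by at most $\mathsf M\mathsf e$.

Initially $\Psi=\mathrm{id}$, there is no counterterm, and $|F-\mathcal Z|\le\mu_0$ with $\mu_0$ negligible. Take $\mu=\sqrt{\mu_0}$. Then $\mathsf M\mu<e^{-1}$, and the total changes are at most $\mathsf M\mu_0=o(\mu)$. So the induction closes.

After $N$ steps, $t$ has decreased by $O(1/N)$ and $\mathsf e\le e^{-N}$. Put $f=\hat F$. Its modes $|l|>N$ sum to at most $\mathsf Me^{-N}$ for $|\operatorname{Im}\varphi|<1$, which gives (10). Every operation preserves reality and holomorphic dependence on $b$. ∎

### Step 5. Transverse splitting along the whole path

From now on all variables are real and $|b|\le\delta$. We use the chart of Lemma 9 and write $c_b=c_Z$.

In the level $H_b=0$, take the sections $\Sigma^{\rm out}=\{x=x_0\}$ and $\Sigma^{\rm in}=\{y=y_0\}$, where $|x_0|=|y_0|=\varrho/4$. Choose the signs so that a separatrix of (4) runs from the first section to the second. For $J$ within a sufficiently high power of $\varepsilon$ of the path, the energy equation determines the remaining hyperbolic coordinate. Thus $(\varphi,J)$ are coordinates on both sections.

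For $H^0$, the passage from $\Sigma^{\rm out}$ to $\Sigma^{\rm in}$ has the form $(\varphi,J)\mapsto(\varphi+\vartheta(J),J)$. It takes time $O(\lambda^{-1}\log(1/\varepsilon))$. During the passage $J$ is constant, the $(q,\hat p)$ vector field has derivatives $O(\lambda)$ in $(q,\hat p)$, and $\psi$ is given by a quadrature. By Gronwall's inequality, the derivatives of any fixed order of this flow are moderate.

By (9), $H_b\circ\Phi$ differs from $H^0+(u\circ\Phi)\,b\cdot W^0$ by a term that is negligible with its derivatives, including those in $b$. A negligible function remains negligible when pulled back by the flow of $H^0$. So variation of constants gives a passage map
$$G_b:\Sigma^{\rm out}\to\Sigma^{\rm in},\qquad(\varphi,J)\mapsto(\varphi',J'),$$
which is negligibly close to the unperturbed one in every fixed $C^j$ norm. In the same sense,
$$\partial_{b_i}J'=-\int\partial_\psi\big((u\circ\Phi)W_i^0\big)\,dt+\text{negligible},\tag{12}$$
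where the integral is taken along the unperturbed passage.

The chart is exact, and $y\,dx$ is exact on each section. By the Poincaré–Cartan invariant, $G_b$ is exact symplectic for $J\cdot d\varphi$. Consequently
$$G_b(\mathbb T_k\times\{c_b(s)\})=\operatorname{graph}\big(c_b(s)+\nabla\Gamma_{s,b}\big)$$
for a function $\Gamma_{s,b}$ on $\mathbb T_k$. The gradient $\nabla\Gamma_{s,b}$ is negligible, together with its derivatives in $(s,\varphi)$.

Along the separatrix, $\theta(t)=\varphi+\theta_s(t)$ with $|\dot\theta_s|\le C$. Also $u\circ\Phi=1+o(1)$, together with its $\psi$-derivatives. Choose the origin of time so that $q(0)=\pi$. Near this point $|\dot q|\asymp\lambda$. The weight $\sin^{2\nu}(q(t)/2)$ therefore has integral $\mathfrak m_s\asymp\sqrt\varepsilon/K$, and it is negligible for $|t|\ge\varepsilon^{1/4}$. Hence (12) gives, in $C^2(\mathbb T_k)$,
$$\partial_{b_i}\nabla\Gamma_{s,b}(\varphi)=-\mathfrak m_s\big(\nabla_\varphi\zeta_i(\varphi+\theta_s^*)+o(1)\big)\tag{13}$$
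for some $\theta_s^*\in\mathbb T^n$ independent of $b$. The dependence of $c_b(s)$ and $\varphi'$ on $b$ contributes negligibly, because $J'-J$ is negligible together with its $(\varphi,J)$-derivatives.

**Lemma 10.** *There is $b$ with $|b|\le\delta$ such that, for every $s\in[0,1]$, we have $\nabla^2\Gamma_{s,b}\ge\eta\,\mathrm{Id}$ at every minimum of $\Gamma_{s,b}$.*

*Proof.* For a unit vector $\mathbf n\in k^\perp$, put
$$\mathcal J(s,\varphi,\mathbf n;b)=\big(\nabla\Gamma_{s,b},\ \nabla^2\Gamma_{s,b}\,\mathbf n,\ \partial_{\mathbf n}^3\Gamma_{s,b}\big)(\varphi)\in\mathbb R^{2d+1}.$$
Suppose that the Hessian at a minimum has an eigenvalue less than $\eta$, with eigenvector $\mathbf n$. Taylor's formula at $\varphi\pm\sqrt\eta\,\mathbf n$ and minimality give $|\partial_{\mathbf n}^3\Gamma_{s,b}|\le C\sqrt\eta$. Thus $|\mathcal J|\le C\sqrt\eta$ at some point of a fixed $\sqrt\eta$-net in the variables $(s,\varphi,\mathbf n)$. These variables have total dimension $2d$, so the net can be chosen with at most $\mathsf M\eta^{-d}$ points.

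Fix a point of the net. The $\zeta_i$ span all 3-jets at every point of $\mathbb T^n$. By (13) and compactness,
$$\partial_b\mathcal J=\mathfrak m_s(\mathcal B+o(1)),$$
where $\mathcal B$ is independent of $b$ and has a uniformly bounded right inverse. On each slice of the ball $|b|\le\delta$ parallel to $(\ker\mathcal B)^\perp$, the map $\mathcal J$ multiplies distances by at least $c\,\mathfrak m_s$. By Fubini's theorem, the proportion of $b$ with $|\mathcal J|\le C\sqrt\eta$ is at most $\mathsf M(\sqrt\eta/\delta)^{2d+1}$.

Summing over the net, the proportion of bad parameters is at most
$$\mathsf M\sqrt\eta\,\delta^{-2d-1}=\mathsf M\delta<1.\qquad∎$$

Fix such a $b$. At a minimum of $\Gamma_{s,b}$ we have $J'=J=c_b(s)$, and $\partial_\varphi J'$ has an inverse of norm at most $2/\eta$. The map $G_b$ has moderate $C^2$ norm. The implicit function theorem therefore applies on a ball of radius $\eta^2/\mathsf M$ in $(J,J')$, and gives:

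**(T)** *For each $s\in[0,1]$ there are continuous functions $\varphi_s^{\rm out}(J,J')$ and $\varphi_s^{\rm in}(J,J')$, defined for $J,J'$ within $\eta^3$ of $c_b(s)$, with moderate values in $k^\perp$, such that $G_b(\varphi_s^{\rm out},J)=(\varphi_s^{\rm in},J')$ modulo $\Lambda$.*

### Step 6. The drifting orbit

Let $i_*=\lceil\eta^{-4}\rceil$, and put $c_i=c_b(i/i_*)$ for $0\le i\le i_*$. Then $|c_{i+1}-c_i|\le\eta^4$. Choose $\mathbf m_i\in\Lambda$ with $|\mathbf m_i-T_0\nabla Z(c_i)|\le\mathsf M$. We find orbit segments from $\Sigma^{\rm in}$ to $\Sigma^{\rm out}$, with $J$ near $c_i$, that are joined by $G_b$.

Let $\mathsf B$ be a moderate number, fixed below. Let $\mathcal X$ be the closed convex set of families $(T^i,z_i)_{0\le i\le i_*}$, where $T^i\in[T_0/2,2T_0]$ and $z_i=(\varphi,J,x,y)$ is a continuous path on $[0,1]$, with $\varphi$ valued in $k^\perp$, satisfying
$$|J(0)-c_i|\le\mathsf B/T_0,\qquad|J(t)-J(0)|\le1/T_0,$$
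$$|x(t)|\le\tfrac\varrho4e^{-\lambda T_0(1-t)/4}+T_0^{-2},\qquad|y(t)|\le\tfrac\varrho4e^{-\lambda T_0t/4}+T_0^{-2}.$$

On these paths $|xy|\le T_0^{-2}$. By (10), Cauchy estimates and Taylor's formula in $J$, the quantities
$$T_0^2f,\qquad T_0^2\,\partial_{(\varphi,x,y)}f,\qquad T_0\,\partial_Jf\tag{14}$$
are negligible, for any moderate $\mathsf B$. Also $\partial_\varphi g$ is negligible. Hence
$$|F-Z|,\ |\partial_\varphi F|\le\tfrac12T_0^{-2},\qquad|\partial_JF-\nabla Z(J(0))|\le\mathsf M/T_0,\tag{15}$$
with $\mathsf M$ independent of $\mathsf B$.

Given an element of $\mathcal X$, write $J_i$ for the action component of $z_i$. Apply (T) at $s=i/i_*$ to the pair $(J_i(1),J_{i+1}(0))$. This defines angles $\varphi_i^{\rm out}$ and $\varphi_{i+1}^{\rm in}$. Put $\varphi_0^{\rm in}=\varphi_{i_*}^{\rm out}=0$.

We now define a new family $(\tilde T^i,\tilde z_i)$. We drop the index $i$ where possible, and evaluate all coefficients on the old path.

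*Hyperbolic variables.* Solve the linear equations
$$\dot{\tilde x}=T\big[(g+y\partial_yg)\tilde x+\partial_yf\big],\qquad\tilde x(1)=x_0,$$
$$\dot{\tilde y}=-T\big[(g+x\partial_xg)\tilde y+\partial_xf\big],\qquad\tilde y(0)=y_0.$$
Both coefficients in parentheses are at least $\lambda/2$. By (14), $\tilde x$ and $\tilde y$ satisfy the bounds defining $\mathcal X$.

*Time and initial action.* Put $\mathcal I(t)=T\int_0^t\big(\partial_JF-\nabla Z(J(0))\big)$. It is moderate by (15). Determine $\tilde T$ and $\tilde J(0)$ from
$$\tilde T\,\nabla Z(\tilde J(0))=\mathbf m_i+\varphi_i^{\rm out}-\varphi_i^{\rm in}-\mathcal I(1),\qquad Z(\tilde J(0))=-(F-Z)(z(0)).$$
The first right side is $T_0\nabla Z(c_i)+O(\mathsf M)$, and the second is $O(T_0^{-2})$. These equations prescribe the coordinates $(v,E)$ of Step 2, within $\mathsf M/T_0$ of those of $c_i$, and then determine $\tilde T$. The solution depends continuously on the data, and
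$$|\tilde J(0)-c_i|+|\tilde T/T_0-1|\le\mathsf M/T_0.$$
This $\mathsf M$ is independent of $\mathsf B$, and we take $\mathsf B$ equal to it.

*Remaining variables.* Set
$$\tilde J(t)=\tilde J(0)-T\int_0^t\partial_\varphi F,\qquad\tilde\varphi(t)=\varphi_i^{\rm in}+t\,\tilde T\,\nabla Z(\tilde J(0))+\mathcal I(t).$$
By (15), $|\tilde J(t)-\tilde J(0)|\le1/T_0$.

We have defined a continuous map of $\mathcal X$ into itself. Its image is bounded and equi-Lipschitz, so Schauder's theorem gives a fixed point.

At the fixed point, each $z_i$ is an orbit segment of $F$ of duration $T^i$ and energy zero. It starts on $\Sigma^{\rm in}$ at the angle $\varphi_i^{\rm in}$, and ends on $\Sigma^{\rm out}$ at the angle $\varphi_i^{\rm out}$ modulo $\Lambda$. By (T), consecutive segments are joined by passages along the separatrix. Together they form one orbit of $H_b$, of duration at most
$$(i_*+1)(2T_0+\mathsf M)\le\eta^{-9}=\exp(36n\,\varepsilon^{-5})<\exp(\varepsilon^{-6}).$$
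In the original coordinates, by (5) and Lemma 6, this orbit starts in $|I|<2r/|\kappa|$ and ends in $|I|>Ar$. Finally, $H_b-H$ is a real polynomial that is $O(|I|^2)$, and
$$\|H_b-H\|_{\mathcal E}\le Cr^{m-2}+C\delta\exp(\varepsilon^{-4})+\langle P_b\rangle\longrightarrow0.$$
This proves Proposition 5, and with it Theorems 2 and 3. ∎
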